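\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\J}{\mathcal J}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Supp}{Supp}

\title{A singly exponential bound for the degree of Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth complex Fano variety $X$ of dimension $n\ge2$ satisfies
$(-K_X)^n\le n^{6n^2}$. The previous general bound, due to Koll\'ar, Miyaoka and
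Mori, is doubly exponential in $n$. There are examples of degree at least
$3^{n^2/6}$, so the logarithm of the largest degree is $n^{2+o(1)}$. We also prove
that the alpha invariant of $X$ is at least $n^{-6n}$, and that any two points of
$X$ are joined by a chain of rational curves of total anticanonical degree at most
$2n$. The last bound is sharp.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\C$. A \emph{Fano manifold} is a smooth projective variety $X$ with
$-K_X$ ample. Put
\[
V(n)=\max\{(-K_X)^n : X\text{ is a Fano manifold of dimension }n\}.
\]
This number has been known to be finite since 1992. We study how fast it grows.

\subsection{Previous results}
Campana \cite{Cam92} and Koll\'ar--Miyaoka--Mori \cite{KMMb} proved that Fano
manifolds are rationally connected. The argument of \cite{KMMb} joins any two
points by a chain of at most $2^n-1$ rational curves, each of anticanonical degree
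at most $n+1$. Gluing the chain into an irreducible curve leads to
\begin{equation}\label{eq:KMM}
V(n)\le\Bigl(3(2^n-1)(n+1)^{(n+1)(2^n-1)}\Bigr)^n ;
\end{equation}
see \cite[Section V.2]{Kol} and \cite[Chapter 5]{Deb01}. To our knowledge, no bound
for all Fano manifolds that grows more slowly than a double exponential has been
obtained since. In the other direction, Debarre \cite[Chapter 5]{Deb01}, extending
examples of Batyrev, showed that $V(n)^{1/n}$ is not bounded by any polynomial.

Much better bounds hold for special classes.
\begin{itemize}
\item In Picard number one, $(-K_X)^n\le (n(n+1))^n$ \cite{Cam91,Nad,KMMa}.
\item For K\"ahler--Einstein Fano manifolds, $(-K_X)^n\le(n+1)^n$ \cite{Fuj}.
\item For toric Fano manifolds, combinatorial arguments give singly exponential
bounds \cite{Deb03,Cas}.
\end{itemize}

Results on singular Fano varieties do not settle the question. Birkar \cite{Bir}
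proved that $\varepsilon$-lc Fano varieties are bounded. Bie, Du and Yu \cite{BDY}
recently bounded their volumes by $C_n\varepsilon^{-(2^n-n-1)}$, with the optimal
exponent, but their constant $C_n$ relies on Birkar's theorem and is not explicit.
In fact, once Gorenstein canonical singularities are allowed, doubly exponential
degrees do occur, even for toric varieties \cite{BKN}.

\subsection{New results}
We show that doubly exponential growth does not occur for manifolds.

\begin{mainthm}\label{thm:A}
For every $n\ge2$,
\[
3^{n^2/6}\le V(n)\le n^{6n^2}.
\]
In particular, $\log V(n)=n^{2+o(1)}$.
\end{mainthm}

The upper bound is the main point. The lower bound comes from an elementary
iteration of the Batyrev--Debarre construction. We do not decide whether the
factor $\log n$ in the upper bound for $\log V(n)$ is necessary.

The upper bound follows from an estimate that holds at every point. Recall that
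Tian's alpha invariant is $\alpha(X)=\inf\{\lct(X,D): 0\le D\sim_\Q -K_X\}$.

\begin{mainthm}\label{thm:B}
Let $X$ be a Fano manifold of dimension $n\ge2$, and let $D\equiv-K_X$ be an
effective $\Q$-divisor. Then $\mult_pD\le n^{6n}$ for every $p\in X$. Consequently
$\alpha(X)\ge n^{-6n}$.
\end{mainthm}

The examples for Theorem \ref{thm:A} have $\alpha(X)\le n\,3^{-n/6}$. So this
estimate is also optimal up to a factor $O(\log n)$ in the exponent.

Our geometric input replaces the total degree $(n+1)(2^n-1)$ of the chains in
\cite{KMMb} by the optimal value $2n$. By a \emph{rational chain} in $X$ we mean a
closed subset $\Gamma$ which is either a point or a connected finite union of
rational curves. Its \emph{degree} $\deg\Gamma$ is the sum of $-K_X\cdot C$ over the
irreducible curves $C\subset\Gamma$. A point has degree $0$.

\begin{mainthm}\label{thm:C}
Let $X$ be a Fano manifold of dimension $n\ge1$, and let $V_1,\dots,V_k\subset X$ be
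nonempty irreducible closed subvarieties. There is a rational chain $\Gamma$ which
meets every $V_i$ and satisfies
\[
\deg\Gamma\le\sum_{i=1}^k\codim_XV_i .
\]
In particular, any two points of $X$ lie on a rational chain of degree at most $2n$.
\end{mainthm}

The value $2n$ cannot be lowered. On $(\PP^1)^n$, a chain joining two points that
differ in every coordinate dominates each factor, so it has degree at least $2n$.

\begin{maincor}\label{cor:D}
For a Fano manifold of dimension $n\ge2$, the absolute value of every Chern number
and the sum of the Betti numbers are at most $n^{6n^2+8n}$.
\end{maincor}

\subsection{The method and its sources}
We follow an idea from Borisov's proof of the boundedness of log terminal Fano
threefolds of given index \cite[Section 4]{Bor}. When the available rational curve
does not move, Borisov avoids gluing it to other curves. He uses the large volume
to produce a divisor with large vanishing. He then scales the divisor down until it
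is log terminal at the generic point of the curve, and gets a contradiction by
intersecting with the curve.

Lemma \ref{lem:step} is a form of this argument that can be iterated. In
\cite{Bor}, the scaling factor comes from the boundedness of the fibres of a
fibration, and the final inequality comes from Kawamata's bound on the length of
extremal curves. Here the scaling factor is supplied by the preceding curve of a
chain, and the inequality comes from Nadel vanishing. The total loss is exponential
in the degree of the chain, which is why we need Theorem \ref{thm:C}.

To prove Theorem \ref{thm:C}, we take rational curves of arbitrary degree that pass
through a very general point and meet all the $V_i$. We let the points that map to
the $V_i$ collide, so that a bubble joining the $V_i$ splits off. The remaining
component still passes through the very general point. It therefore moves in the
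expected dimension, and this limits the degree of the bubble.

The spaces of polynomial maps with base points that we use are familiar from work
of Drinfeld, Givental and Braverman; see \cite{Giv,Bra}. The collision was suggested
by the topological recursion relation of Gromov--Witten theory, although the proof
uses no virtual classes. A related linear estimate occurs in OpenAI's
Gromov--Witten proof of the generalized Mukai conjecture. As stated in
\cite[Section 2]{Li}, for pseudoindex at least two it gives independent curve
classes $\gamma_1,\dots,\gamma_{\rho(X)}$ whose two-point correspondences have
nonzero product, with $\sum_j(-K_X\cdot\gamma_j-1)\le n$. That estimate does not
bound the total degree of a chain through two prescribed points, and we do not use it.

\section{Standard results}

From now on $X$ is a Fano manifold of dimension $n\ge 1$ and $L=-K_X$. The
\emph{degree} of a morphism $f\colon\PP^1\to X$ is $\deg f^*L$. Theorems
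\ref{thm:A}--\ref{thm:C} rely on the following published results.

\begin{enumerate}
\item[(R1)] Every finite subset of $X$ is contained in the image of a morphism
$\PP^1\to X$. See \cite{Cam92,KMMb,KMMc} and \cite[IV.3.9, V.2.13]{Kol}.

\item[(R2)] Let $x\in X$ be very general, that is, outside a suitable countable
union of proper closed subsets. Then $f^*T_X$ is globally generated for every
$f\colon\PP^1\to X$ whose image contains $x$ \cite[II.3.11]{Kol}. If such an $f$ has
degree $d$, then $h^1(f^*T_X(-1))=0$ and $h^0(f^*T_X(-1))=d$. Hence the scheme
\[
M_d=\{f\colon\PP^1\to X \;:\; \deg f^*L=d,\ f(\infty)=x\}
\]
is empty or smooth of pure dimension $d$, for every $d\ge0$ \cite[II.1.7]{Kol}.

\item[(R3)] (Angehrn--Siu \cite{AS}.) If $A$ is an ample divisor, then $K_X+jA$ is
base point free for all integers $j\ge \frac{n(n+1)}2+1$. In particular, $mL$ is base
point free for $m=\frac{n(n+1)}2$.

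\item[(R4)] Let $\Delta$ be an effective $\Q$-divisor on $X$, with multiplier ideal
$\J(\Delta)$.
\begin{enumerate}
\item[(a)] If $A$ is an integral divisor and $A-\Delta$ is ample, then
$H^i(X,\OO_X(K_X+A)\otimes\J(\Delta))=0$ for $i>0$ (Nadel vanishing).
\item[(b)] If $\mult_p\Delta<1$, then $\J(\Delta)$ is trivial at $p$. Equivalently,
$(X,\Delta)$ is klt at $p$.
\item[(c)] If $\mult_p\Delta\ge n+j-1$ for an integer $j\ge1$, then
$\J(\Delta)\subset\mathfrak m_p^{\,j}$.
\end{enumerate}
See \cite[9.4.8, 9.5.13 and 9.3.2]{Laz}.

\item[(R5)] (Mumford; \cite[1.8.5]{Laz}.) Let $B$ be an ample base point free divisor
and $\mathcal F$ a coherent sheaf. If $H^i(X,\mathcal F(-iB))=0$ for all $i>0$, then
$\mathcal F$ is globally generated.
\end{enumerate}

\section{Short chains: proof of Theorem \ref{thm:C}}

Put $c=\sum_i\codim_XV_i$. Choose points $y_i\in V_i$, and a point $x$ as in (R2)
different from all the $y_i$. By (R1) there is a morphism $f_0\colon\PP^1\to X$ whose
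image contains $x,y_1,\dots,y_k$. After reparametrizing, $f_0(\infty)=x$. Each $y_i$
is then the image of a point of $\A^1=\PP^1\setminus\{\infty\}$. Let $d\ge1$ be the
degree of $f_0$. We need no bound on $d$.

Let $\delta$ be the least degree of a rational chain that meets all the $V_i$. Such
chains exist, since $f_0(\PP^1)$ is one. We must prove that $\delta\le c$. We will
construct a closed subset $W$ of an affine space with
\[
d+1-c\le\dim W\le d+1-\delta .
\]

\subsection*{Step 1: an affine parameter space}
Choose $h\ge1$ such that $H=hL$ is very ample, and let $X\subset\PP^N$ be the
corresponding embedding. Fix a vector $\hat x\in\C^{N+1}$ representing $x$. For
$j\ge0$, let $\mathcal A_j\cong\A^{(N+1)hj}$ be the affine space of vector-valued
polynomials
\[
P(t)=\hat x\,t^{hj}+v_1t^{hj-1}+\dots+v_{hj},\qquad v_1,\dots,v_{hj}\in\C^{N+1}.
\]
A morphism in $M_j$ is given by a unique $P\in\mathcal A_j$. This identifies $M_j$
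with the locally closed subset of $\mathcal A_j$ where $P$ satisfies the homogeneous
equations of $X$ and the $N+1$ entries of $P$ have no common root. In particular
$M_0=\{\hat x\}$.

\subsection*{Step 2: colliding the marked points}
Consider the evaluation morphism
\[
M_d\times\A^k\to X^k,\qquad (f,s_1,\dots,s_k)\mapsto(f(s_1),\dots,f(s_k)).
\]
The preimage of $V_1\times\dots\times V_k$ is nonempty, by the choice of $f_0$. Let
$Z$ be an irreducible component of this preimage. The source has pure dimension
$d+k$ by (R2), the target is smooth, and $V_1\times\dots\times V_k$ has codimension
$c$. Therefore
\[
\dim Z\ge d+k-c .
\]
Let $\overline Z$ be the closure of $Z$ in $\mathcal A_d\times\A^k$, and put
\[
W=\overline Z\cap\{s_1=\dots=s_k\}.
\]

We claim that $W$ is nonempty. The group $\C^*$ acts on $\mathcal A_d\times\A^k$ by
\[
\lambda\cdot(P(t),s_1,\dots,s_k)=(\lambda^{hd}P(t/\lambda),\lambda s_1,\dots,\lambda s_k).
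\]
This action preserves $M_d\times\A^k$, and the evaluation morphism is invariant.
As $\C^*$ is connected, it preserves $Z$, and hence $\overline Z$. When $\lambda\to0$,
every orbit converges to $(\hat x\,t^{hd},0,\dots,0)$. This point therefore lies in $W$.

Since $W$ is nonempty and is cut out of the irreducible variety $\overline Z$ by
$k-1$ equations, Krull's theorem gives
\begin{equation}\label{eq:lower}
\dim W\ge \dim Z-(k-1)\ge d+1-c .
\end{equation}

\subsection*{Step 3: the points of $W$}

\begin{lemma}\label{lem:bubble}
Let $(P,s,\dots,s)\in W$. There are an integer $j$ with $0\le j\le d-\delta$, an
element $G\in M_j$, and a monic polynomial $u\in\C[t]$ of degree $d-\delta-j$, such that
\[
P(t)=(t-s)^{h\delta}\,u(t)^h\,G(t).
\]
\end{lemma}

\begin{proof}
Write $P=QG$, where $Q\in\C[t]$ is the monic greatest common divisor of the entries
of $P$. Since $P$ lies in the closure of $M_d$, it satisfies the homogeneous
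equations of $X$, and so does $G$. The entries of $G$ have no common root, and the
leading coefficient of $G$ is $\hat x$. Thus $G$ defines a morphism
$g\colon\PP^1\to X$, possibly constant, with $g(\infty)=x$. If $j=\deg g^*L$, then $G$
has polynomial degree $\deg g^*H=hj$. Hence $G\in M_j$ and $\deg Q=h(d-j)$. It remains
to prove two assertions:
\begin{enumerate}
\item[(i)] $\ord_aQ$ is divisible by $h$ for every $a\in\A^1$;
\item[(ii)] $\ord_sQ\ge h\delta$.
\end{enumerate}

Choose a smooth pointed curve $(T,0)$ and a morphism
\[
T\to\overline Z,\qquad \tau\mapsto(P_\tau,s_1(\tau),\dots,s_k(\tau)),
\]
which sends $0$ to $(P,s,\dots,s)$ and sends $T\setminus\{0\}$ into $Z$. The
homogenized entries of $P_\tau$ are sections of
$\mathcal N=\mathrm{pr}_2^*\OO_{\PP^1}(hd)$ on the smooth surface $T\times\PP^1$. Let
$\mathfrak b$ be their base ideal. There are no base points on $T\times\{\infty\}$,
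because $\hat x\neq0$. So the zero set of $\mathfrak b$ is the finite set
$\{(0,a):Q(a)=0\}$.

Let $\sigma\colon S\to T\times\PP^1$ be a sequence of point blow-ups over this set
such that $\mathfrak b\cdot\OO_S=\OO_S(-R)$ for an effective exceptional divisor $R$.
We obtain a morphism $\Phi\colon S\to X$ with
\[
\Phi^*\OO_X(H)\cong\sigma^*\mathcal N\otimes\OO_S(-R).
\]
Let $C\cong\PP^1$ be the strict transform of $\{0\}\times\PP^1$. Write $R$ and the
fibre $S_0$ of $S\to T$ over $0$ as
\[
R=\sum_aR_a,\qquad S_0=C+\sum_aF_a .
\]
Here $a$ runs over the roots of $Q$, and $R_a$ and $F_a$ are effective divisors with
support $\sigma^{-1}(0,a)$. When $a\in\A^1$ is not a root of $Q$, set $R_a=F_a=0$.

On $C\setminus\{\infty\}$ the ideal $\mathfrak b\cdot\OO_C$ is generated by $Q$, so
$R_a\cdot C=\ord_aQ$. We have $R_a\cdot S_0=0$ and $\sigma^*\mathcal N\cdot F_a=0$,
because $R_a$ and $F_a$ are $\sigma$-exceptional. Divisors lying over different
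points $a$ are disjoint. It follows that
\begin{equation}\label{eq:bubble}
h\,(L\cdot\Phi_*F_a)=\Phi^*H\cdot F_a=-R_a\cdot F_a=R_a\cdot C=\ord_aQ .
\end{equation}
Since $L\cdot\Phi_*F_a$ is an integer, this proves (i).

The set $\sigma^{-1}(0,s)$ is a point or a connected union of smooth rational
curves. Hence $\Gamma=\Phi(\sigma^{-1}(0,s))$ is a rational chain. Every curve in
$\Gamma$ occurs in $\Phi_*F_s$ with a positive integer coefficient, so
$\deg\Gamma\le L\cdot\Phi_*F_s$.

For each $i$, the section $\tau\mapsto(\tau,s_i(\tau))$ of $T\times\PP^1\to T$ lifts
to a morphism $\tilde s_i\colon T\to S$, and $\tilde s_i(0)\in\sigma^{-1}(0,s)$. The
composite $\Phi\circ\tilde s_i$ maps $T\setminus\{0\}$ into the closed set $V_i$, so
it also maps $0$ into $V_i$. Thus $\Gamma$ meets every $V_i$, and therefore
$\deg\Gamma\ge\delta$. Together with \eqref{eq:bubble}, this proves (ii).
\end{proof}

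\subsection*{Step 4: the dimension count}
Identify the monic polynomials of degree $r$ with $\A^r$. By Lemma \ref{lem:bubble},
$W$ is contained in the union of the images of the finitely many morphisms
\begin{align*}
\A^1\times\A^{d-\delta-j}\times M_j&\longrightarrow\mathcal A_d\times\A^k
\qquad(0\le j\le d-\delta),\\
(s,u,G)&\longmapsto\bigl((t-s)^{h\delta}u^hG,\ s,\dots,s\bigr).
\end{align*}
By (R2), each nonempty source has dimension $1+(d-\delta-j)+j=d+1-\delta$. Hence
$\dim W\le d+1-\delta$. Comparing with \eqref{eq:lower} gives $\delta\le c$. This
proves Theorem \ref{thm:C}. \qed

\section{Multiplicities and the upper bound}

Fix an integer $m\ge1$ such that $B=mL$ is base point free. Let $D\equiv L$ be an
effective $\Q$-divisor, and define
\[
\mu(p)=\max\{1,\mult_pD\}\qquad(p\in X).
\]
The next lemma compares the values of $\mu$ along a curve. The curve need not move,
and it may be contained in $\Supp D$.

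\begin{lemma}\label{lem:step}
Let $C\subset X$ be an irreducible curve, and put $e=L\cdot C$. For all $p,q\in C$,
\[
\mu(p)\le n(1+me)\,\mu(q).
\]
\end{lemma}

\begin{proof}
Let $\theta$ be a rational number with $0<\theta<1/\mu(q)$, and put
$\J=\J(\theta D)$. Then $\mult_q(\theta D)<1$, so $\J$ is trivial at $q$ by (R4b).

Since $\theta<1$, the $\Q$-divisor $L+jB-\theta D$ is ample for every $j\ge0$. As
$K_X+L=0$, Nadel vanishing gives
\[
H^i(X,\J\otimes\OO_X(jB))=0\qquad(i>0,\ j\ge0).
\]
Cohomology in degrees $i>n$ vanishes for every twist. By (R5), the sheaf
$\J\otimes\OO_X(nB)$ is globally generated. So there is a section $w$ of $\OO_X(nB)$
which lies in $\J\otimes\OO_X(nB)$ and does not vanish at $q$.

The pullback of $w$ to the normalization of $C$ is a nonzero section of a line
bundle of degree $nme$. It vanishes to order at least $\ord_pw$ at any point over
$p$. Hence $\ord_pw\le nme$, and so $\J\not\subset\mathfrak m_p^{\,nme+1}$. By (R4c),
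\[
\theta\mult_pD<n+nme .
\]
Letting $\theta$ tend to $1/\mu(q)$, we get $\mult_pD\le n(1+me)\mu(q)$. The right-hand
side is also at least $1$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We may assume that $p\in\Supp D$. Choose a point $p_0\notin\Supp D$, so that
$\mu(p_0)=1$. By Theorem \ref{thm:C}, the points $p_0$ and $p$ lie on a rational
chain of degree at most $2n$. By connectedness, we can choose distinct irreducible
components $C_1,\dots,C_\ell$ of this chain, and points $p_1,\dots,p_\ell=p$, such that
$p_{i-1},p_i\in C_i$. The positive integers $e_i=L\cdot C_i$ satisfy $\sum e_i\le2n$.

For every integer $e\ge1$ we have $n(1+me)\le(n(m+1))^e$. Applying Lemma
\ref{lem:step} to each $C_i$ gives
\begin{equation}\label{eq:general}
\mult_pD\le\prod_{i=1}^\ell n(1+me_i)\le\bigl(n(m+1)\bigr)^{2n}.
\end{equation}
By (R3) we may take $m=n(n+1)/2$. For $n\ge2$ this gives $m+1\le n^2$, and so
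$\mult_pD\le n^{6n}$.

By (R4b), the pair $(X,\theta D)$ is then klt for all rational $0<\theta<n^{-6n}$.
Hence $\alpha(X)\ge n^{-6n}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:A}]
Fix $p\in X$ and a rational number $\nu$ with $0<\nu<(L^n)^{1/n}$. Let $r$ be large
and divisible. Then
\[
h^0(X,rL)=\frac{L^n}{n!}r^n+O(r^{n-1}).
\]
Vanishing to order at least $r\nu$ at $p$ imposes at most
\[
\binom{r\nu+n-1}{n}=\frac{\nu^n}{n!}r^n+O(r^{n-1})
\]
linear conditions. So there is an effective $\Q$-divisor $D\sim_\Q L$ with
$\mult_pD\ge\nu$. Theorem \ref{thm:B} gives $\nu\le n^{6n}$. Letting $\nu$ tend to
$(L^n)^{1/n}$, we obtain $L^n\le n^{6n^2}$.
\end{proof}

\begin{remark}
We have not tried to optimize the constant $6$. By \eqref{eq:general}, one has
$(-K_X)^n\le(n(m+1))^{2n^2}$ whenever $-mK_X$ is base point free, so bounds of lower
order in Fujita's freeness problem reduce the constant. One could also combine
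Theorem \ref{thm:C} with the gluing method of \cite{KMMb} instead of Lemma
\ref{lem:step}. Both methods lose a power of $n$ for each curve of the chain. This
is the source of the factor $\log n$ between the two bounds for $\log V(n)$.
\end{remark}

\section{The lower bound}

For $n=2$, the plane has degree $9\ge3^{2/3}$. For $n\ge3$ we use towers of
$\PP^3$-bundles.

Call a pair $(Y,\xi)$ \emph{admissible} if $Y$ is a smooth projective variety, the
divisors $\xi$ and $A=-K_Y-4\xi$ are base point free, and $A+\xi$ is ample. In this
case $-K_Y=(A+\xi)+3\xi$ is ample. Since $A$ and $\xi$ are nef,
\begin{equation}\label{eq:adm}
(-K_Y)^r\ge4^r\xi^r,\qquad r=\dim Y .
\end{equation}

\begin{lemma}\label{lem:tower}
For every $r\ge3$ there is an admissible pair $(Y,\xi)$ of dimension $r$ with
$\xi^r\ge3^{(r^2-3r-10)/6}$.
\end{lemma}

\begin{proof}
For $r=3,4,5$, take $Y=\PP^r$ with its hyperplane class. This pair is admissible,
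$\xi^r=1$, and $r^2-3r-10\le0$.

We now pass from dimension $r$ to dimension $r+3$. Given $(Y,\xi)$, let
\[
\pi\colon Y'=\PP_Y\bigl(\OO_Y^{\oplus3}\oplus\OO_Y(3\xi)\bigr)\to Y
\]
be the bundle of one-dimensional quotients, and let $\xi'$ be the tautological class.
The vector bundle is globally generated, so $\xi'$ is base point free. We have
\[
-K_{Y'}=4\xi'+\pi^*(-K_Y-3\xi)=4\xi'+\pi^*(A+\xi).
\]
Thus $A'=-K_{Y'}-4\xi'=\pi^*(A+\xi)$ is base point free. The class $\xi'$ is positive
on curves contracted by $\pi$, and $A'$ is positive on all other curves. So the base
point free divisor $A'+\xi'$ is positive on every curve, and is therefore ample.
Hence $(Y',\xi')$ is admissible.

The projective bundle relation $\xi'^3(\xi'-3\pi^*\xi)=0$ gives
\[
\xi'^{\,r+3}=\xi'^3\cdot(3\pi^*\xi)^r=3^r\xi^r .
\]
Replacing $r$ by $r+3$ increases $(r^2-3r-10)/6$ by exactly $r$. This completes the
induction.
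\end{proof}

By \eqref{eq:adm} and Lemma \ref{lem:tower}, for $n\ge3$ we have
\[
V(n)\ge 3^{n^2/6}\cdot\Bigl(\frac4{\sqrt3}\Bigr)^n\cdot3^{-5/3}\ge3^{n^2/6},
\]
because $(4/\sqrt3)^3>9>3^{5/3}$. This completes the proof of Theorem \ref{thm:A}.

On these examples, the section count of the previous section gives, for every
$\nu<3^{n/6}$, an effective $D\sim_\Q-K_Y$ with multiplicity at least $\nu$ at a point.
By (R4c) with $j=1$, they satisfy $\alpha(Y)\le n\,3^{-n/6}$, as claimed in the
introduction.

\section{Chern numbers and Betti numbers}

We need two more published facts.
\begin{enumerate}
\item[(R6)] If $B$ is ample and base point free on a smooth projective $n$-fold $X$,
then $K_X+(n+2)B$ is very ample \cite[1.8.23]{Laz}.
\item[(R7)] Let $E$ be a nef vector bundle on a smooth projective $r$-fold, $H$ an
ample divisor, and $c_I(E)$ a monomial of weight $i\le r$ in the Chern classes of $E$.
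Then $0\le c_I(E)\cdot H^{r-i}\le c_1(E)^i\cdot H^{r-i}$ \cite[Corollary 2.6]{DPS}.
\end{enumerate}

\begin{proof}[Proof of Corollary \ref{cor:D}]
By (R3) and (R6), $H=hL$ is very ample for $h=\frac{n(n+1)(n+2)}2-1\le2n^3$. By
Theorem \ref{thm:A}, the number $v=H^n$ satisfies $v\le(2n^3)^nn^{6n^2}$.

Let $X=Y_n\supset Y_{n-1}\supset\dots\supset Y_0$ be successive general hyperplane
sections for $H$. For $r\ge1$, the bundle $E=\Omega_{Y_r}(2H)$ is a quotient of the
restriction of $\Omega_{\PP^N}(2)$, so it is globally generated. By adjunction,
$c_1(E)\equiv(n+r-1/h)H$. Thus (R7) gives
\[
0\le c_I(E)\cdot H^{r-i}\le(2n)^iv
\]
for every Chern monomial of weight $i$. We have
\[
c_j(\Omega_{Y_r})=\sum_{i=0}^j\binom{r-i}{j-i}c_i(E)(-2H)^{j-i},
\]
and
\[
\sum_{i=0}^j\binom{r-i}{j-i}2^{j-i}(2n)^i\le(j+1)(2n)^j\le(4n)^j .
\]
Expanding products shows that every Chern number of $Y_r$ has absolute value at most
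$(4n)^rv$. In particular this holds for the topological Euler characteristic
$\chi(Y_r)$.

Let $b(Y)$ denote the sum of the Betti numbers of $Y$. By the Lefschetz hyperplane
theorem and Poincar\'e duality, $\sum_{i\ne r}b_i(Y_r)\le2b(Y_{r-1})$. Therefore
\[
b(Y_r)\le|\chi(Y_r)|+2\sum_{i\neq r}b_i(Y_r)\le(4n)^rv+4\,b(Y_{r-1}).
\]
Since $b(Y_0)=v$, we obtain $b(X)\le4^nv\sum_{r=0}^nn^r\le2(4n)^nv$. Finally, for
$n\ge2$,
\[
2(4n)^nv\le2(8n^4)^nn^{6n^2}\le n^{6n^2+8n}. \qedhere
\]
\end{proof}

\end{document}
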